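\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\1}{\mathbf 1}
\newcommand{\Pn}{\mathbb P_n}
\newcommand{\eps}{\epsilon}

\title{On the existence of priors with optimal posterior concentration rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in every dominated experiment, and under every pseudo-metric loss, any uniform rate achieved by an estimator is achieved by a posterior distribution, up to a factor two in the radius. No entropy, testing or likelihood condition is needed, and the posterior mass outside the ball is controlled by the error probability of the estimator. Adaptive risk bounds transfer in the same generality. Adaptive bounds in probability do not always transfer, and we determine the exact exponent lost. These results answer a question of Hoffmann, Rousseau and Schmidt-Hieber. In density estimation we obtain, for all positive H\"older exponents, one prior that is adaptive in all $L^r$ norms, $1\le r\le\infty$, with no superfluous logarithm. We also give an explicit prior that is adaptive in sup-norm with polynomially small remaining mass.
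\end{abstract}

\section{Introduction}

\subsection{Setting}

Let $\mathcal E^n=\{P^n_\theta:\theta\in\Theta\}$ be an experiment with observation $Y^n$, and let $\ell$ be a loss. The posterior of a prior $\pi=\pi_n$ concentrates at the rate $\eps_n(\cdot)$ if
\begin{equation}\label{conc}
\sup_{\theta_0\in\Theta}E^n_{\theta_0}\big[P^\pi(\theta:\ell(\theta,\theta_0)>\eps_n(\theta_0)\mid Y^n)\big]\to0 .
\end{equation}
A constant $\eps_n(\cdot)$ corresponds to minimax estimation. Adaptation over classes $\Theta_\beta$ with rates $\eps_n(\beta)$ corresponds to $\eps_n(\theta)=\inf\{\eps_n(\beta):\theta\in\Theta_\beta\}$.

The theory of Ghosal, Ghosh and van der Vaart \cite{GGV} applies to losses that are comparable to a testing distance. Hoffmann, Rousseau and Schmidt-Hieber \cite{HRS} showed that this approach loses the optimal rate for losses such as the sup-norm. In their question (I) they asked for a generic construction of a prior with minimax concentration, and for an adaptive version of it. Their Theorem 4.1 provides such a prior when a sieve can be partitioned so that certain likelihood ratios are uniformly small. This condition has to be established anew for each model and loss. Later work has treated particular models, and the survey \cite[Section 6.4]{Maleki} lists general losses as an open problem. We study three questions.
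\begin{enumerate}
\item[(I)] For which experiments and losses does some posterior concentrate at the minimax rate, and how small can the left-hand side of \eqref{conc} be?
\item[(II)] Does the existence of an adaptive estimator imply the existence of an adaptive prior?
\item[(III)] In density estimation, can one prior be adaptive over the whole H\"older scale and in several norms at once?
\end{enumerate}

\subsection{Main results}

Our generic bounds are nonasymptotic, so we drop the index $n$. Let
\begin{align*}
\delta^*(\eps)&=\inf_{\hat\theta}\sup_{\theta_0\in\Theta}P_{\theta_0}\big(\ell(\hat\theta,\theta_0)>\eps\big),\\
\alpha^*(\eps)&=\inf_{\pi}\sup_{\theta_0\in\Theta}E_{\theta_0}\big[P^\pi(\theta:\ell(\theta,\theta_0)>\eps\mid Y)\big].
\end{align*}
Theorem \ref{main} in Section \ref{sec:generic} answers (I). For every dominated experiment and every pseudo-metric $\ell$,
\begin{equation}\label{sandwich}
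\delta^*(2\eps)\le\alpha^*(2\eps)\le4\,\delta^*(\eps)\log\frac{e}{\delta^*(\eps)} .
\end{equation}
If the experiment is totally bounded in total variation, then $\alpha^*(2\eps)\le2\delta^*(\eps)$. Both factors 2 are optimal, and this last inequality can fail without total boundedness. The structural conditions of \cite[Theorem 4.1]{HRS} are thus replaced by the existence of an estimator, which is also necessary.

Section \ref{sec:adapt} answers (II). If an estimator is adaptive for some moment of the loss, then so is some posterior. Suppose instead that the estimator only satisfies $\ell(\hat\theta,\theta)\le\eps(\theta)$ with probability $1-\delta$. Then the posterior mass that can be guaranteed outside a ball of radius about $M\eps(\theta_0)$ is of order
\[
\delta^{\log M/\log(M\rho)},\qquad \rho=\sup\eps/\inf\eps ,
\]
and the exponent is sharp. In particular, adaptive estimation in probability does not imply adaptive concentration.

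Section \ref{sec:density} treats (III). The generic bound gives a prior that adapts simultaneously in all $L^r$ norms, with no lower bound on the density. A separate, explicit construction extends the sup-norm result of \cite[Proposition 3]{HRS} from smoothness $\beta>1/2$ to all $\beta>0$.

Section \ref{sec:discussion} considers priors that do not depend on $n$, shows that the lower bound of \cite{HRS} is not attainable in general, and discusses earlier work. The proofs are in Section \ref{sec:proofs} and the Appendix.

\section{Generic upper and lower bounds}\label{sec:generic}

Throughout, the $P_\theta$ have densities $p_\theta$ with respect to a $\sigma$-finite measure $\mu$. The loss $\ell$ is a pseudo-metric on a measurable space containing $\Theta$, and each $\ell(\cdot,\theta)$ is measurable. Estimators take values in this space and may be randomised. A prior is required to have a posterior that is defined $P_\theta$-almost surely for every $\theta$, so each $P_\theta$ must be absolutely continuous with respect to the marginal law of $Y$. Domination is therefore needed for \eqref{conc} to make sense. A prior is \emph{discrete} if it is carried by a countable set. The experiment is \emph{totally bounded} if $\{P_\theta\}$ is totally bounded in total variation.

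\begin{theorem}\label{main}
The inequalities \eqref{sandwich} hold for every $\eps>0$, with $0\log(e/0)=0$. If the experiment is totally bounded, then
\begin{equation}\label{two}
\alpha^*(2\eps)\le2\,\delta^*(\eps).
\end{equation}
Discrete priors suffice for both upper bounds.
\end{theorem}

For a sequence of experiments with $\delta_n^*(\eps_n)\to0$, the theorem gives concentration at the rate $2\eps_n$, and
\[
\log\delta_n^*(2\eps_n)\le\log\alpha_n^*(2\eps_n)\le(1+o(1))\log\delta_n^*(\eps_n).
\]
The next result shows that \eqref{two} is sharp in three respects.

\begin{proposition}\label{sharp}
\begin{enumerate}
\item[(i)] For $0<\delta\le1/2$ there is a finite experiment with $\delta^*(\eps)\le\delta$ and $\alpha^*(\eps)\ge2\delta(1-\delta)$ for all $\eps<1$.
\item[(ii)] For $N\ge2$ there is a finite experiment with $\delta^*(1)=0$ and $\alpha^*(\eps)\ge1-1/N$ for all $\eps<2$.
\item[(iii)] There is $c>0$ such that, for every sufficiently small $\delta>0$, some dominated experiment has $\delta^*(\eps)\le\delta$ and $\alpha^*(\eps)\ge(2+c)\delta$ for all $\eps<1$.
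\end{enumerate}
\end{proposition}

We do not know whether the logarithm in \eqref{sandwich} can be replaced by a constant larger than 2. It affects neither the rate nor the exponent of the remaining mass.

All our generic upper bounds follow from one inequality, in which the loss plays no role. Let $W_\theta$, $\theta\in\Theta$, be measurable functions of the data with values in $[0,\infty)$. For a discrete prior $\pi$, the posterior mean of $W_\theta(Y)$ is
\begin{equation}\label{defg}
g_\pi=\frac{a_\pi}{m_\pi},\qquad a_\pi=\sum_\theta\pi(\theta)W_\theta p_\theta,\qquad m_\pi=\sum_\theta\pi(\theta)p_\theta .
\end{equation}

\begin{theorem}\label{transfer}
Let $\eta>0$.
\begin{enumerate}
\item[(i)] Let $q>1$ and $q'=q/(q-1)$, and suppose that $E_\theta W_\theta^q<\infty$ for every $\theta$. There is a discrete prior $\pi$ such that
\[
E_{\theta_0}g_\pi^q\le(q')^q\,E_{\theta_0}W_{\theta_0}^q+\eta\qquad\text{for all }\theta_0\in\Theta .
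\]
\item[(ii)] If the experiment is totally bounded and the $W_\theta$ are uniformly bounded, there is a discrete prior $\pi$ such that
\[
E_{\theta_0}g_\pi\le E_{\theta_0}W_{\theta_0}+\eta\qquad\text{for all }\theta_0\in\Theta .
\]
\end{enumerate}
\end{theorem}

For any prior, $E_{\theta_0}g_\pi$ and $E_{\theta_0}W_{\theta_0}$ agree on average over $\theta_0\sim\pi$. The theorem turns this identity into an inequality at every $\theta_0$. The prior in (i) is an approximate minimiser of the convex functional $\int a_\pi^qm_\pi^{1-q}\,d\mu$, and the prior in (ii) is a fixed point.

\begin{remark}
One may take for $W_\theta$ the indicator that at least one of several estimators misses its target, each under its own loss. The resulting posterior concentrates under all these losses at once, for instance in Hellinger distance and for finitely many functionals.
\end{remark}

\section{Adaptive concentration}\label{sec:adapt}

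We now let the radius be a function $\eps:\Theta\to(0,\infty)$ with $\inf\eps>0$.

\subsection{Adaptive risk bounds}

\begin{theorem}\label{moments}
Let $0<s<r$ and suppose that $E_\theta\,\ell(\hat\theta,\theta)^r\le\eps(\theta)^r$ for all $\theta$. There is a discrete prior $\pi$ such that
\[
E_{\theta_0}E^\pi[\ell(\theta,\theta_0)^s\mid Y]\le\frac{3\cdot2^s\,r}{r-s}\,\eps(\theta_0)^s\qquad\text{for all }\theta_0\in\Theta .
\]
If the experiment is totally bounded, $\ell$ is bounded and $r\ge1$, then for every $\eta>0$ there is a discrete prior such that
\[
E_{\theta_0}E^\pi[\ell(\theta,\theta_0)^r\mid Y]\le2^rE_{\theta_0}\ell(\hat\theta,\theta_0)^r+\eta\qquad\text{for all }\theta_0\in\Theta .
\]
\end{theorem}

Conversely, a draw from the posterior is a randomised estimator. Hence a rate $\eps_n(\cdot)$ is achieved in some positive moment by an estimator if and only if it is achieved in some positive moment by a posterior. In that case Markov's inequality gives \eqref{conc} at the rate $M_n\eps_n(\cdot)$ for every $M_n\to\infty$.

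\begin{remark}
Exponential tails are inherited too. Suppose that $P_\theta(\ell(\hat\theta,\theta)>t)\le e^{-cnt^2}$ for all $t\ge\eps(\theta)$, and put $W_\theta=\exp(cn\ell(\hat\theta,\theta)^2/4)$. Then $E_\theta W_\theta^2\le2e^{cn\eps(\theta)^2/2}$. Theorem \ref{transfer}(i) with $q=2$ and $\eta=1$, together with Markov's inequality, gives
\[
E_{\theta_0}P^\pi\big(\ell(\theta,\theta_0)>4\eps(\theta_0)\mid Y\big)\le4e^{-3cn\eps(\theta_0)^2/4}\qquad\text{for all }\theta_0 .
\]
\end{remark}

\subsection{Adaptive bounds in probability}

Let $M>1$ and $0<\delta\le1/2$. Assume that $\rho=\sup\eps/\inf\eps$ is finite, and set
\[
\kappa=\frac{\log M}{\log(M\rho)} .
\]
We consider estimators that satisfy
\begin{equation}\label{inprob}
P_\theta\big(\ell(\hat\theta,\theta)>\eps(\theta)\big)\le\delta\qquad\text{for all }\theta\in\Theta .
\end{equation}

\begin{theorem}\label{prob}
\begin{enumerate}
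\item[(i)] If \eqref{inprob} holds, there is a discrete prior such that
\[
\sup_{\theta_0}E_{\theta_0}P^\pi\big(\ell(\theta,\theta_0)>(M+1)\eps(\theta_0)\mid Y\big)\le10\,\delta^\kappa\log(e/\delta^\kappa).
\]
In a totally bounded experiment the right-hand side can be replaced by $4\delta^\kappa$.
\item[(ii)] For every integer $K\ge0$ there are a finite experiment with $\Theta\subset\mathbb R$ and $\ell(\theta,\theta')=|\theta-\theta'|$, a function $\eps$ with $\rho=M^K$, and an estimator satisfying \eqref{inprob}, such that every prior has
\[
\max_{\theta_0}E_{\theta_0}P^\pi\big(\ell(\theta,\theta_0)\ge(M-1)\eps(\theta_0)\mid Y\big)\ge\delta^\kappa/4 .
\]
\end{enumerate}
\end{theorem}

Let $\delta_n\to0$. By (i), the condition
\[
\log\rho_n=o\big(\log(1/\delta_n)\big)
\]
gives \eqref{conc} with a fixed multiple of $\eps_n(\cdot)$. It is exactly the condition under which $\delta_n^{\kappa_n}\to0$ for fixed $M$. In the other direction, apply (ii) with $K_n=\lceil\log(1/\delta_n)\rceil$ and any $M_n\to\infty$. The estimator then attains $\eps_n(\cdot)$ with probability tending to one. Yet for every prior there is a $\theta_0$ under which the expected posterior mass at distance at least $(M_n-1)\eps_n(\theta_0)$ is at least $1/(4e)$.

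\section{Upper bounds in density estimation}\label{sec:density}

We observe $Y^n=(Y_1,\dots,Y_n)$, independent with a common density on $[0,1]$. Let $(\Psi_{j,k}:j\ge0,\ k\in I_j)$ be a continuously differentiable, boundary corrected, orthonormal wavelet basis \cite{CDV}, with the scaling functions included in level $0$. We use only that $|I_j|\le C2^j$, that $\Psi_{j,k}$ is supported in an interval of length at most $C2^{-j}$, and that
\begin{equation}\label{wave}
\sum_k|\Psi_{j,k}|\le C2^{j/2},\qquad\sum_k|\Psi'_{j,k}|\le C2^{3j/2}.
\end{equation}
As in \cite{HRS}, define
\[
\mathcal H(\beta,L)=\{\theta:|\theta_{j,k}|\le L2^{-j(\beta+1/2)}\text{ for all }j,k\},\qquad u_\theta=\sum_{j,k}\theta_{j,k}\Psi_{j,k}.
\]
The target rates are the usual minimax ones,
\[
\eps_{n,r}(\beta)=n^{-\beta/(2\beta+1)}\quad(1\le r<\infty),\qquad\eps_{n,\infty}(\beta)=(n/\log n)^{-\beta/(2\beta+1)} .
\]

\subsection{Adaptive concentration under all $L^r$ losses}

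Let $\mathcal F(\beta,L)$ be the set of probability densities of the form $u_\theta$ with $\theta\in\mathcal H(\beta,L)$. These densities may vanish.

\begin{theorem}\label{allr}
Let $\beta_1,L>0$. There are discrete priors $\pi_n$ on $\mathcal F(\beta_1,L)$ and constants $C_r$ such that, for all $1\le r\le\infty$, $\beta\ge\beta_1$, $M\ge1$ and $n\ge3$,
\[
\sup_{f_0\in\mathcal F(\beta,L)}E^n_{f_0}P^{\pi_n}\big(f:\|f-f_0\|_r>M\eps_{n,r}(\beta)\mid Y^n\big)\le C_rM^{-1/2}.
\]
\end{theorem}

The prior depends on none of $r$, $\beta$ and $M$. By comparison, each of the two spike and slab priors of \cite[Section 3]{HRS} is optimal for one of $r=2$ and $r=\infty$ and suboptimal for the other.

\subsection{Adaptive concentration under sup-norm loss: a lattice prior}

Theorem \ref{allr} needs $M\to\infty$. For densities bounded away from zero, an explicit prior works in sup-norm with a fixed $M$. For $\theta\ne0$ put $f_\theta=u_\theta^2/\|\theta\|_2^2$. The parameter set and the loss are those of \cite[Proposition 3]{HRS}:
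\begin{gather*}
\mathcal H'(\beta,L)=\{\theta\in\mathcal H(\beta,L):\|\theta\|_2=1,\ u_\theta\ge c\},\\
\ell_\infty(\theta,\theta')=\sum_j2^{j/2}\max_k|\theta_{j,k}-\theta'_{j,k}| ,
\end{gather*}
where $c>0$ is fixed. With $\phi=\phi_0\sqrt{\log n/n}$, consider the finite set
\[
\mathcal D_n=\{\theta\in\mathcal H(\beta_1,2L)\setminus\{0\}:\ \theta_{j,k}\in\phi\mathbb Z\text{ for all }j,k,\ u_\theta\ge0\}
\]
and the prior
\begin{equation}\label{lattice}
\pi_n(\theta)\propto\|\theta\|_2^{2n}\,e^{-n\|\theta\|_2^2},\qquad\theta\in\mathcal D_n .
\end{equation}
The weights cancel the normalising constant of $f_\theta$ and make the log-posterior a concave function of $\theta$.

\begin{theorem}\label{sup}
Let $\beta_1,L,B>0$ and $\phi_0^2\ge600(B+2)$. There is $M>0$ such that, for all large $n$ and all $\beta\ge\beta_1$, the prior \eqref{lattice} satisfies
\[
\sup_{\theta_0\in\mathcal H'(\beta,L)}E^n_{\theta_0}P^{\pi_n}\big(\theta:\ell_\infty(\theta/\|\theta\|_2,\theta_0)>M\eps_{n,\infty}(\beta)\mid Y^n\big)\le n^{-B}.
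\]
\end{theorem}

By \eqref{wave}, the same bound holds for the loss $\|f_\theta-f_{\theta_0}\|_\infty$, with a larger $M$.

\section{Further results and discussion}\label{sec:discussion}

\subsection{Priors that do not depend on $n$}

Like those of \cite{HRS}, the priors above depend on $n$. For a constant radius this can be avoided when the error probabilities are summable.

\begin{proposition}\label{fixed}
Let $(\mathcal E^n)$ be dominated experiments with a common parameter set, and let
\[
\delta_n=\sup_\theta P^n_\theta(\ell(\hat\theta_n,\theta)>\eps_n).
\]
If $\sum_n\delta_n<\infty$, then a single discrete prior satisfies \eqref{conc} at the rate $2\eps_n$.
\end{proposition}

The condition $\delta_n\to0$ is not enough. Take $\Theta=\mathbb Q$, $Y^n\sim\mathcal N(\theta,1/n)$ and $\eps_n=(\log\log n)^{1/4}/\sqrt n$. Any prior has an atom $\theta_*$. The interval $B_n=[\theta_*+\eps_n,\theta_*+4\eps_n]$ contains the $\eps_n$-ball around any $\theta_0\in[\theta_*+2\eps_n,\theta_*+3\eps_n]$. Under such a $\theta_0$, with probability tending to one,
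\[
P^\pi(B_n\mid Y^n)\le\pi(B_n)e^{8n\eps_n^2}/\pi(\theta_*).
\]
Along $n=100^j$ the sets $B_n$ are eventually disjoint, so $\pi(B_n)\le1/j$ infinitely often, while $e^{8n\eps_n^2}=o(j)$. Thus no fixed prior concentrates uniformly at the rate $\eps_n$, although $Y^n$ attains the rate $\eps_n/2$.

\subsection{The modulus of continuity}

Theorem 2.1 of \cite{HRS} bounds the remaining posterior mass from below by $e^{-Cn\Omega_n^2}$, where
\[
\Omega_n=\inf\{d(\theta,\theta'):\ell(\theta,\theta')\ge2\eps_n\}
\]
and $d$ is the Euclidean distance in a Gaussian model. Their Theorem 4.1 matches this bound under its conditions. By \eqref{sandwich}, the quantity that governs the general case is $\delta^*_n$, and it can be much larger.

Let $Y^n\sim\mathcal N(\theta,n^{-1}I_n)$, $\Theta=\{0\}\cup\{\pm n^{-5/8}\}^n$ and $\ell(\theta,\theta')=\big|\|\theta\|_2-\|\theta'\|_2\big|$. For any $0<\eps_n<n^{-1/8}/2$ we have $n\Omega_n^2=n^{3/4}$. The statistic $n\|Y^n\|_2^2$ has mean $n$ or $n+n^{3/4}$ and variance $O(n)$. So $\delta_n^*\to0$ at every positive radius, and some posterior concentrates at the rate $\eps_n$.

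On the other hand, the likelihood ratio of the uniform mixture over $\Theta\setminus\{0\}$ has second moment $\cosh(n^{-1/4})^n\le e^{\sqrt n/2}$ under $P_0^n$. By the Cauchy--Schwarz inequality, a test of $\theta=0$ with both errors at most $\delta$ has $(1-\delta)^2\le\delta e^{\sqrt n/2}$. Hence $\alpha_n^*(\eps_n)\ge e^{-\sqrt n/2}/4$, and no prior attains $e^{-Cn\Omega_n^2}$ for any $C>0$.

\subsection{Relation to other works}

Generic priors were constructed in \cite{GGV} for the Hellinger distance, under entropy conditions, and in \cite{HRS} for other losses, under the partition conditions mentioned above. Ritov, Bickel, Gamst and Kleijn \cite{RBGK} showed that a uniformly convergent estimator forces the posterior to converge at the same rate on a set of prior probability one. They also obtained, from finite approximations of the model, Bayes procedures with minimax rates for a combination of losses. Theorem \ref{main} bounds the posterior mass itself, at every parameter value. Its constant 2 has the same origin as in the bound of Cover and Hart \cite{CH}.

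The fixed point argument for Theorem \ref{transfer}(ii) is close to that of M\"uller and Norets \cite{MN}, who used it to find priors whose credible sets have frequentist coverage; see also \cite{DRS}. That argument needs compactness, and Proposition \ref{sharp}(iii) shows that its conclusion can fail otherwise. The variational argument for Theorem \ref{transfer}(i) needs none. Its last step is the computation familiar from the inequalities of Hardy and Doob. The counterexample in Proposition \ref{sharp}(iii) combines a theorem of Lin and Sternfeld \cite{LS} with the encoding of fixed points by imitation games \cite{MT,Bab}.

In density estimation, Gin\'e and Nickl \cite{GN} studied concentration in $L^r$, and Castillo \cite{Cas} obtained optimal nonadaptive rates in sup-norm. Gao and Zhou \cite{GZ} obtained exact adaptive rates in Hellinger distance. Exact adaptive sup-norm rates were known for $\beta>1/2$ \cite{HRS,Nau} and, with histogram priors, for $\beta\le1$ \cite{CM}. For $\beta\le1/2$ the rate in \cite{Nau} has an extra factor $\log n$. All three papers assume that the density is bounded away from zero. The lattice for $\sqrt f$ in Theorem \ref{sup}, and the comparison of lattice points through an injection, come from \cite{HRS}. The weights \eqref{lattice} and the self-improving error bound \eqref{boot} are what remove the restriction on $\beta$.

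Apart from \eqref{lattice}, our priors are existence results. They depend on the estimator one starts from, and they give no information on a prior chosen in advance.

\section{Proofs}\label{sec:proofs}

We may assume that estimators are not randomised. Indeed, adjoining the value of a randomised estimator to the data changes neither the likelihood, nor the posterior, nor total variation distances.

\subsection{Proof of Theorem \ref{transfer}}

By the Halmos--Savage lemma \cite{HS}, there is a countable set $\Theta_0\subset\Theta$ such that any event that is null under all $P_\theta$, $\theta\in\Theta_0$, is null under all $P_\theta$, $\theta\in\Theta$. Let $\pi_0$ be a probability on $\Theta_0$ with positive weights. In case (i), choose the weights so that $\sum_\theta\pi_0(\theta)E_\theta W_\theta^q<\infty$. The set $\{m_{\pi_0}>0\}$ has probability one under every $P_\theta$, and we restrict $\mu$ to it. We use \eqref{defg} also for unnormalised weights $\pi$; normalising them does not change $g_\pi$.

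\medskip\noindent\emph{Proof of (i).}
Let $\mathcal C$ be the set of summable functions $\pi$ on $\Theta$ with $\pi\ge\pi_0$. It is complete for the norm $\|\pi\|_1=\sum_\theta|\pi(\theta)|$, and each of its elements has countable support. Put
\[
\Phi(\pi)=\int a_\pi^q\,m_\pi^{1-q}\,d\mu\in[0,\infty],\qquad\pi\in\mathcal C .
\]
By Jensen's inequality, $\Phi(\pi_0)\le\sum_\theta\pi_0(\theta)E_\theta W_\theta^q<\infty$.

The functional $\Phi$ is lower semicontinuous. Indeed, if $\pi_i\to\pi$, then $m_{\pi_i}\to m_\pi$ in $L^1(\mu)$, so every subsequence has a further subsequence converging almost everywhere. Moreover, $\liminf a_{\pi_i}\ge a_\pi$ pointwise by Fatou's lemma for sums. Fatou's lemma for $\mu$ then gives $\liminf\Phi(\pi_i)\ge\Phi(\pi)$.

Ekeland's principle \cite{Eke} states that if a function on a complete metric space is lower semicontinuous, bounded below and finite somewhere, then for any $\eta'>0$ there is a point of finite value from which it decreases by at most $\eta'$ times the distance. With $\eta'=\eta/q'$, we obtain $\pi\in\mathcal C$ such that $\Phi(\pi)<\infty$ and
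\begin{equation}\label{ekeland}
\Phi(\pi+t\1_{\{\theta_0\}})\ge\Phi(\pi)-\eta't\qquad\text{for all }t>0,\ \theta_0\in\Theta .
\end{equation}

Fix $\theta_0$ and write $W=W_{\theta_0}$, $p=p_{\theta_0}$, $g=g_\pi$ and
\[
\varphi_t=(a_\pi+tWp)^q(m_\pi+tp)^{1-q}.
\]
The map $(a,m)\mapsto a^qm^{1-q}$ is convex and positively homogeneous, hence subadditive. So the quotient $(\varphi_t-\varphi_0)/t$ is bounded above by the integrable function $W^qp$, and it decreases almost everywhere, as $t\downarrow0$, to
\[
\dot\varphi_0=\big(qg^{q-1}W-(q-1)g^q\big)p .
\]
By \eqref{ekeland} and monotone convergence, $\int\dot\varphi_0\,d\mu\ge-\eta'$. Young's inequality gives
\[
qg^{q-1}W\le\frac{q-1}{q'}\,g^q+(q')^{q-1}W^q,
\]
so that $\dot\varphi_0\le\big((q')^{q-1}W^q-g^q/q'\big)p$. Integrating, we find
\[
E_{\theta_0}g^q\le(q')^qE_{\theta_0}W^q+q'\eta' ,
\]
which is the claim.

\medskip\noindent\emph{Proof of (ii).}
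By scaling, assume that $0\le W_\theta\le1$, and put $R(\theta)=E_\theta W_\theta$. Partition $\Theta$ into finitely many cells of total variation diameter at most $\eta/3$. In the $i$th cell choose $\theta_i$ such that $R(\theta_i)$ is within $\eta/3$ of the infimum of $R$ on the cell. For a probability vector $x$, let
\[
\pi_x=\sum_ix_i\1_{\{\theta_i\}}+\frac\eta3\pi_0,\qquad F_i(x)=E_{\theta_i}g_{\pi_x}-R(\theta_i).
\]
The map $F$ is continuous, by dominated convergence. Since
\[
\sum_\theta\pi_x(\theta)\big(E_\theta g_{\pi_x}-R(\theta)\big)=\int g_{\pi_x}m_{\pi_x}\,d\mu-\int a_{\pi_x}\,d\mu=0,
\]
we have $\langle x,F(x)\rangle\le\eta/3$ for all $x$.

By Brouwer's theorem, some $x$ equals the Euclidean projection of $x+F(x)$ on the simplex. Then $\langle x'-x,F(x)\rangle\le0$ for every probability vector $x'$, so $F_i(x)\le\eta/3$ for all $i$. For $\theta_0$ in the $i$th cell,
\[
E_{\theta_0}g_{\pi_x}\le E_{\theta_i}g_{\pi_x}+\eta/3\le R(\theta_i)+2\eta/3\le R(\theta_0)+\eta .\qquad\qed
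\]

\subsection{Proof of Theorem \ref{main} and of Proposition \ref{fixed}}

A draw from the posterior is a randomised estimator, which gives the lower bound in \eqref{sandwich}.

For the upper bounds we may assume $\delta^*(\eps)<1$. Take $\delta\in(\delta^*(\eps),1)$ and an estimator with error probability at most $\delta$. Put $W_\theta=\1\{\ell(\hat\theta,\theta)>\eps\}$. By the triangle inequality,
\begin{equation}\label{tri}
P^\pi(\ell(\theta,\theta_0)>2\eps\mid Y)\le W_{\theta_0}+g_\pi .
\end{equation}
In the totally bounded case, Theorem \ref{transfer}(ii) bounds the expectation of \eqref{tri} by $2\delta+\eta$. In general, Theorem \ref{transfer}(i) bounds it by $\delta+q'\delta^{1/q}+\eta^{1/q}$. For $0<u<1$,
\begin{equation}\label{optq}
q'=\log(e/u)\quad\Longrightarrow\quad q'u^{1/q}=q'u\,u^{-1/q'}\le e\,u\log(e/u).
\end{equation}
Apply this with $u=\delta$, and let $\eta\downarrow0$ and $\delta\downarrow\delta^*(\eps)$. This proves the theorem.

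For Proposition \ref{fixed}, choose positive $b_n\to\infty$ with $\sum_nb_n\delta_n<\infty$. Consider the dominated experiment in which one draws $n$ with probability $2^{-n}$ and then observes $(n,Y^n)$. Its posterior given $(n,Y^n)$ is the posterior in $\mathcal E^n$. Apply Theorem \ref{transfer}(i) with $q=2$, $\eta=1$ and
\[
W_\theta=(2^nb_n)^{1/2}\,\1\{\ell(\hat\theta_n,\theta)>\eps_n\}.
\]
We obtain one prior such that, for all $\theta_0$,
\[
\sum_nb_nE^n_{\theta_0}\big[P^\pi(\ell(\hat\theta_n,\theta)>\eps_n\mid Y^n)^2\big]\le S:=4\sum_nb_n\delta_n+1 .
\]
By \eqref{tri}, the left-hand side of \eqref{conc} at radius $2\eps_n$ is at most $\delta_n+(S/b_n)^{1/2}$, which tends to zero. \qed

\subsection{Proof of Theorem \ref{moments}}

Take $W_\theta=\ell(\hat\theta,\theta)^s$, $q=r/s$ and $\eta=\inf\eps^r$. Theorem \ref{transfer}(i) gives $E_{\theta_0}g_\pi\le(q'+1)\eps(\theta_0)^s$, where $q'=r/(r-s)$. Since $\ell(\theta,\theta_0)^s\le2^s(W_\theta+W_{\theta_0})$, the posterior moment has expectation at most
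\[
2^s(q'+2)\eps(\theta_0)^s\le3\cdot2^sq'\eps(\theta_0)^s .
\]
For the second claim, apply Theorem \ref{transfer}(ii) to $W_\theta=\ell(\hat\theta,\theta)^r$ and use $\ell(\theta,\theta_0)^r\le2^{r-1}(W_\theta+W_{\theta_0})$. \qed

\subsection{Proof of Theorem \ref{prob}}

\emph{Proof of (i).} Rescale $\ell$ so that $\inf\eps=1$. For $q\ge1$, define $s>0$ by $(M\rho)^{sq}=1/\delta$, so that $M^{-s}=\delta^{\kappa/q}$. Put
\[
W_\theta=\min\{\ell(\hat\theta,\theta),M\rho\}^s .
\]
By \eqref{inprob}, $E_\theta W_\theta^q\le\eps(\theta)^{sq}+1\le2\eps(\theta)^{sq}$. If $\ell(\hat\theta,\theta_0)\le\eps(\theta_0)$ and $\ell(\theta,\theta_0)>(M+1)\eps(\theta_0)$, then $W_\theta\ge(M\eps(\theta_0))^s$. The expected posterior mass in the statement is therefore at most
\[
\delta+\delta^{\kappa/q}\,\eps(\theta_0)^{-s}E_{\theta_0}g_\pi .
\]
In the totally bounded case, Theorem \ref{transfer}(ii) with $q=\eta=1$ bounds this by $\delta+3\delta^\kappa$. In general, Theorem \ref{transfer}(i) with $\eta=1$ bounds it by $\delta+3q'\delta^{\kappa/q}$, and we apply \eqref{optq} with $u=\delta^\kappa$. Since $\delta\le\delta^\kappa$ and $1+3e<10$, both claims follow.

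\medskip\noindent\emph{Proof of (ii).} Here $\kappa=1/(K+1)$. For $0\le k\le K$ let $x_k=M^{K+1}+M^k$ and $\eps(\pm x_k)=M^k$. Arrange the set $\Theta=\{\pm x_k\}$ on a cycle in the order
\[
x_0,\dots,x_K,-x_0,\dots,-x_K,
\]
and write $\theta^+$ for the successor of $\theta$. Then $|\theta^+-\theta|\ge(M-1)\eps(\theta)$.

Under $P_\theta$, let $Y$ be the predecessor of $\theta$ with probability $\gamma_\theta$, and let $Y=\theta$ otherwise. Take $\gamma_{\pm x_0}=\delta$ and $\gamma_\theta=1/2$ for all other $\theta$. Since $x_k-x_{k-1}\le M^k$, the estimator $\hat\theta=Y$ satisfies \eqref{inprob}.

Given $Y=\theta$, the posterior is carried by $\{\theta,\theta^+\}$, and the odds of $\theta^+$ are
\[
o_\theta=\frac{\pi(\theta^+)\gamma_{\theta^+}}{\pi(\theta)(1-\gamma_\theta)} .
\]
If $\pi$ vanishes somewhere, then $o_\theta=\infty$ for some $\theta$. Otherwise the product of the $2(K+1)$ odds equals $\delta^2/(1-\delta)^2$. In both cases some $\theta_0$ has $o_{\theta_0}\ge\delta^\kappa$. Under $P_{\theta_0}$ the event $Y=\theta_0$ has probability at least $1/2$, and on it $\theta_0^+$ has posterior mass at least $\delta^\kappa/2$. \qed

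\subsection{Proof of Theorem \ref{allr}}

We first construct, for each $r\in\{2,3,\dots,\infty\}$, an estimator such that
\begin{equation}\label{est}
\sup_{f\in\mathcal F(\beta,L)}\big(E_f\|\hat f_r-f\|_r^2\big)^{1/2}\le A_r\,\eps_{n,r}(\beta)\qquad\text{for all }\beta\ge\beta_1,
\end{equation}
with $A_r\ge1$ independent of $n$ and $\beta$. This is levelwise thresholding in the spirit of \cite{KPT}; we include the argument for completeness. Constants may depend on $r$, $\beta_1$, $L$ and the basis. The densities in $\mathcal F(\beta_1,L)$ are uniformly bounded.

Let $J$ be the least integer with $2^J\ge n^{1/(2\beta_1+1)}$. Write $\Pn$ for the empirical measure and $P$ for the law of $Y_1$. For each level $j$ put
\[
Q_j=\sum_k(P\Psi_{j,k})\Psi_{j,k},\qquad\hat Q_j=\sum_k(\Pn\Psi_{j,k})\Psi_{j,k},\qquad\xi_j=\big((\Pn-P)\Psi_{j,k}\big)_k .
\]
By \eqref{wave}, $\|Q_j\|_r\le C2^{-j\beta}$ and
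\[
\zeta_j:=\|\hat Q_j-Q_j\|_r\le C2^{j(1/2-1/r)}|\xi_j|_r,
\]
where $|\cdot|_r$ is the $r$-norm of a vector.

Let $r<\infty$ and $j\le J$. Rosenthal's inequality gives $E|\xi_{j,k}|^r\le Cn^{-r/2}$, so $E|\xi_j|_r\le C2^{j/r}n^{-1/2}$. By duality, $|\xi_j|_r$ is the supremum of $\Pn-P$ over functions $\sum_kc_k\Psi_{j,k}$ with $|c|_{r/(r-1)}\le1$. These have variance at most $C$ and are bounded by $C\sqrt n$. Talagrand's inequality \cite{Bou} states that such a supremum $Z$, over a class with variances at most $v$ and uniform bound $b$, satisfies
\[
P\big(Z>2EZ+C\sqrt{vy/n}+Cby/n\big)\le e^{-y}.
\]
Take $y=2^{j/r}+x$ and $\tau_j=A2^{j/2}n^{-1/2}$ with $A$ large. Then
\[
P\big(\zeta_j>\tau_j+A2^{j/2}n^{-1/2}x\big)\le\exp(-2^{j/r}-x),\qquad x\ge0 .
\]
For $r=\infty$ take $\tau_j=A2^{j/2}(\log n/n)^{1/2}$. Since $2^{J/2}\log n\le C\sqrt n$, Bernstein's inequality and a union bound give the same inequality with right-hand side $Cn^{-2}e^{-x}$. In both cases,
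\begin{equation}\label{over}
\sum_{j\le J}\big(E(\zeta_j-\tau_j)_+^2\big)^{1/2}\le Cn^{-1/2}.
\end{equation}

Let $\hat f_r=\sum_{j\le J}(1-\tau_j/\|\hat Q_j\|_r)_+\hat Q_j$. Its $j$th term is within $\tau_j$ of $\hat Q_j$ and has norm at most $\|Q_j\|_r+(\zeta_j-\tau_j)_+$. Hence
\[
\|\hat f_r-f\|_r\le2\sum_{j\le J}\min(\tau_j,\|Q_j\|_r)+\sum_{j>J}\|Q_j\|_r+\sum_{j\le J}(\zeta_j-\tau_j)_+ .
\]
The first two sums are at most $C\eps_{n,r}(\beta)$, uniformly in $\beta\ge\beta_1$. With \eqref{over}, this proves \eqref{est}.

We now combine the losses. Put $t=1-\log\log n/\log n\in[1/2,1)$. For every finite $r$ and every $\beta$ we have $\eps_{n,r}(\beta)^t=\eps_{n,\infty}(\beta)$. Define
\[
W_f=\|f-\hat f_\infty\|_\infty+\sum_{r=2}^\infty2^{-r}A_r^{-1}\|f-\hat f_r\|_r^{\,t}.
\]
By \eqref{est} and the inequalities of Minkowski and Jensen, $(E_fW_f^2)^{1/2}\le(A_\infty+1)\eps_{n,\infty}(\beta)$ on $\mathcal F(\beta,L)$. Theorem \ref{transfer}(i) with $q=2$ and $\eta=1/n$ gives a prior such that
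\[
E_{f_0}(g_\pi+W_{f_0})\le C\eps_{n,\infty}(\beta)\qquad\text{for all }\beta\ge\beta_1,\ f_0\in\mathcal F(\beta,L).
\]
Since $t\le1$, the triangle inequality gives
\[
\|f-f_0\|_\infty\le W_f+W_{f_0},\qquad\|f-f_0\|_r^t\le2^rA_r(W_f+W_{f_0}).
\]
Markov's inequality yields the bound $C_rM^{-t}\le C_rM^{-1/2}$ for $r\in\{2,3,\dots,\infty\}$. The remaining values of $r$ follow because $\|\cdot\|_r$ increases with $r$. \qed

\subsection{Proof of Theorem \ref{sup}}

Constants, and the meaning of ``$n$ large'', depend only on $\beta_1,L,c,\phi_0$ and the basis. Fix $\theta_0=(\theta^0_{j,k})\in\mathcal H'(\beta,L)$. Write $u_0=u_{\theta_0}$, $\Delta(\theta)=\ell_\infty(\theta,\theta_0)$, and $P$ for the law of $Y_1$. By \eqref{wave}, $\|u_\theta-u_0\|_\infty\le C\Delta(\theta)$.

Let $J$ be the largest $j$ with $2L2^{-j(\beta_1+1/2)}\ge\phi$, and put $h=2^J/n$. Then $2^J\asymp(n/\log n)^{1/(2\beta_1+1)}$, so $h$ tends to zero polynomially. At levels $j>J$ the elements of $\mathcal D_n$ vanish and $|\theta^0_{j,k}|<\phi/2$. Put
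\[
e_n=\sum_j2^{j/2}\min\big(\max_k|\theta^0_{j,k}|,\phi\big)\le C\eps_{n,\infty}(\beta)\le C(h\log n)^{1/2}.
\]
Let $\theta^*$ be obtained by rounding each coordinate of $\theta_0$ to a nearest point of $\phi\mathbb Z$, and write $u^*=u_{\theta^*}$. Then $|\theta^*_{j,k}|\le2|\theta^0_{j,k}|$ and $\Delta(\theta^*)\le e_n$. For $n$ large, $u^*\ge u_0/2$ and $\theta^*\in\mathcal D_n$. The posterior on $\mathcal D_n$ is proportional to $e^{\mathcal L(\theta)}$, where
\[
\mathcal L(\theta)=2\sum_{i=1}^n\log u_\theta(Y_i)-n\|\theta\|_2^2 .
\]

\emph{Step 1: localisation.} Using $x\le e^{x-1}$ and $\|u_0\|_2=1$, we find for $\theta\in\mathcal D_n$
\begin{align*}
Ee^{(\mathcal L(\theta)-\mathcal L(\theta_0))/2}&=\langle u_\theta,u_0\rangle^ne^{-n(\|\theta\|_2^2-1)/2}\le e^{-n\|\theta-\theta_0\|_2^2/2},\\
Ee^{(\mathcal L(\theta_0)-\mathcal L(\theta^*))/2}&\le\exp\Big(n\int\frac{(u^*-u_0)^2(u^*+2u_0)}{2u^*}\Big)\le e^{Cnh\log n}.
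\end{align*}
The posterior mass of $\theta$ is at most $\min(1,e^{\mathcal L(\theta)-\mathcal L(\theta^*)})\le e^{(\mathcal L(\theta)-\mathcal L(\theta^*))/4}$. Also $\log|\mathcal D_n|\le Cnh\log n$. The Cauchy--Schwarz inequality therefore gives
\[
EP^{\pi_n}\big(\|\theta-\theta_0\|_2>h^{1/2}\log n\mid Y^n\big)\le e^{Cnh\log n-nh(\log n)^2/4}\le e^{-(\log n)^2}.
\]
For the remaining $\theta\in\mathcal D_n$,
\[
\Delta(\theta)\le\sum_j\min\big(2^{j/2}h^{1/2}\log n,\ 3L2^{-j\beta_1}\big)\le n^{-a}
\]
for some $a>0$ and $n$ large. We take $a$ small enough that also $2^{J/2}\phi\le n^{-a}$.

\emph{Step 2: the score.} Split $[0,1]$ into $N=\lceil nh^{1/2}\rceil$ intervals $I$ of equal length. Let $\mathcal G_n$ be the event on which
\[
|(\Pn-P)(\Psi_{j,k}/u^*)|\le\phi/8,\qquad|(\Pn-P)(I)|\le h^{1/4}(\log n)/N
\]
for all $j\le J$, all $k$ and all $I$. The functions $\Psi_{j,k}/u^*$ have second moment at most 4 and are bounded by $C2^{J/2}=o(1/\phi)$. By Bernstein's inequality, each condition of the first kind fails with probability at most $2n^{-\phi_0^2/600}$. Each condition of the second kind fails with probability at most $2e^{-(\log n)^2/C}$. Hence $P^n_{\theta_0}(\mathcal G_n^c)\le Cn^{-B-1}$.

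We work on $\mathcal G_n$. Let $\theta$ be any vector that vanishes above level $J$ and has $\Delta(\theta)\le2n^{-a}$. Write $u=u_\theta$ and $D=\Delta(\theta)+e_n$. Both $u$ and $u^*$ lie between $c/2$ and $C$. For $j\le J$,
\[
\frac1{2n}\frac{\partial\mathcal L}{\partial\theta_{j,k}}(\theta)=\int\Psi_{j,k}\Big(\frac{u_0^2}u-u\Big)+(\Pn-P)\frac{\Psi_{j,k}}{u^*}+(\Pn-P)G,
\]
where $G=\Psi_{j,k}(u^*-u)/(uu^*)$. We have $u_0^2/u-u=-2(u-u_0)+(u-u_0)^2/u$ and $\|\Psi_{j,k}\|_1\le C2^{-j/2}$. So the integral equals $-2(\theta_{j,k}-\theta^0_{j,k})$, up to an error of at most $C2^{-j/2}n^{-a}D$.

By \eqref{wave}, any $v$ in the span of the levels up to $J$ satisfies $\|v'\|_\infty\le C2^J\|v\|_\infty$. Therefore $\|G\|_\infty\le C2^{j/2}D$ and $\|G'\|_\infty\le C2^{J+j/2}D$. The support of $G$ meets at most $CN2^{-j}$ intervals $I$, and each has $(\Pn+P)(I)\le C/N$. Replacing $G$ on each interval by its value at one point gives
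\[
|(\Pn-P)G|\le C2^{-j/2}D\big(h^{1/4}\log n+2^J/N\big),\qquad 2^J/N\le h^{1/2}.
\]
Thus there is $b>0$ such that, for $n$ large,
\begin{equation}\label{score}
\Big|\frac1{2n}\frac{\partial\mathcal L}{\partial\theta_{j,k}}(\theta)+2(\theta_{j,k}-\theta^0_{j,k})\Big|\le\frac\phi8+t_j(\theta),\qquad t_j(\theta)=n^{-b}2^{-j/2}\big(\Delta(\theta)+e_n\big).
\end{equation}

\emph{Step 3: moving one coordinate.} For $j\le J$, $k\in I_j$ and $\sigma=\pm1$, let
\[
S_{j,k,\sigma}=\big\{\theta\in\mathcal D_n:\ \Delta(\theta)\le n^{-a},\ \sigma(\theta_{j,k}-\theta^0_{j,k})\ge3\phi/4+t_j(\theta)\big\}.
\]
For $\theta$ in this set, let $\theta'$ be obtained by subtracting $\sigma\phi$ from the coordinate $(j,k)$. Along the segment from $\theta$ to $\theta'$, the function $\Delta$ changes by at most $2^{j/2}\phi\le n^{-a}$. So $u_{\theta'}>0$, the bound \eqref{score} applies along the segment, and $t_j$ changes by at most $n^{-b}\phi\le\phi/8$. The new coordinate either lies between $\theta_{j,k}$ and $\theta^0_{j,k}$ or equals $\theta^*_{j,k}$. Hence $\theta'\in\mathcal D_n$. Integrating \eqref{score} along the segment gives
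\[
\mathcal L(\theta')-\mathcal L(\theta)\ge2n\phi\big(2\sigma(\theta_{j,k}-\theta^0_{j,k})-\phi-\phi/4-t_j(\theta)\big)\ge n\phi^2/2 .
\]
The map $\theta\mapsto\theta'$ is injective, so $S_{j,k,\sigma}$ has posterior mass at most $n^{-\phi_0^2/2}$. There are at most $Cn$ such sets.

\emph{Step 4: conclusion.} Let $\theta\in\mathcal D_n$ have $\Delta(\theta)\le n^{-a}$ and belong to none of these sets. Then $|\theta_{j,k}-\theta^0_{j,k}|<3\phi/4+t_j(\theta)$ for $j\le J$. Put $m_{j,k}=\min(|\theta^0_{j,k}|,\phi)$.

If $\theta_{j,k}=0$, the error in this coordinate is at most $m_{j,k}+t_j(\theta)$. Otherwise $|\theta_{j,k}|\ge\phi$, which forces $\phi\le4(m_{j,k}+t_j(\theta))$, and the error is at most $3m_{j,k}+4t_j(\theta)$. For $j>J$ the error equals $m_{j,k}$. Summing over the levels,
\begin{equation}\label{boot}
\Delta(\theta)\le3e_n+4(J+1)n^{-b}\big(\Delta(\theta)+e_n\big).
\end{equation}
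Hence $\Delta(\theta)\le4e_n$ for $n$ large. Finally, $|\|\theta\|_2-1|\le C\Delta(\theta)$ and $\ell_\infty(\theta_0,0)\le C$, so
\[
\ell_\infty(\theta/\|\theta\|_2,\theta_0)\le Ce_n\le M\eps_{n,\infty}(\beta).
\]
The three exceptional contributions from Steps 1--3 add up to at most $n^{-B}$ for $n$ large. \qed

\appendix
\section*{Appendix: Proof of Proposition \ref{sharp}}

\emph{Proof of (i).} Let $\Theta=\{-1,1\}$ with the discrete metric, and let $Y=\theta$ with probability $1-\delta$ and $Y=-\theta$ otherwise. Choose $\theta_0$ with prior mass at most $1/2$. The posterior mass of $-\theta_0$ is at least $\delta$ if $Y=\theta_0$, and at least $1-\delta$ otherwise. Its expectation is at least $2\delta(1-\delta)$.

\medskip\noindent\emph{Proof of (ii).} Let $\Theta=\{0,\dots,N\}$ and $Y=\1\{\theta\ne0\}$. Put $\ell(0,i)=1$ and $\ell(i,j)=2$ for distinct $i,j\ge1$. The estimator $0$ is always within distance 1 of the parameter. Given $Y=1$, the posterior is carried by $\{1,\dots,N\}$ and gives mass at most $1/N$ to one of these points.

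\medskip\noindent\emph{Proof of (iii).} Lin and Sternfeld \cite{LS} proved that every convex subset of a normed space that is not totally bounded admits a Lipschitz self-map whose displacement is bounded away from zero. Apply this to
\[
\mathcal Z=\Big\{z=(z_i)_{i\ge1}:\sum_i|z_i|\le1\Big\}
\]
with the Euclidean norm $\|\cdot\|$. We obtain a $\lambda$-Lipschitz map $T:\mathcal Z\to\mathcal Z$ with $\|T(z)-z\|\ge\gamma>0$ for all $z$. Put $T_+=T$, and let $T_-$ be the identity.

Let $\nu$ be the law of a sequence $\sigma=(\sigma_i)_{i\ge0}$ of independent random signs. For $z,x\in\mathcal Z$ and $0<\tau\le1/3$, define
\[
v_z=\sum_{i\ge1}z_i\sigma_i-\tfrac12\|z\|^2\sigma_0,\qquad k_z=1+\tau v_z,\qquad h_x=1+\tfrac12\Big(\sigma_0+\sum_{i\ge1}x_i\sigma_i\Big).
\]
Then $k_z\in[1/2,3/2]$ and $h_x\in[0,2]$ are $\nu$-densities, $h_x$ is affine in $x$, and
\begin{equation}\label{imit}
\int v_zh_x\,d\nu=\tfrac14\big(\|x\|^2-\|z-x\|^2\big).\tag{A.1}
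\end{equation}
Let $\Theta=\{+,-\}\times\mathcal Z$ with the loss $\ell((s,z),(s',z'))=\1\{s\ne s'\}$. Under $(s,z)$, the observation $(S,\sigma)$ has density $(1-\delta)k_z$ on $\{S=s\}$ and $\delta h_{T_s(z)}$ on $\{S=-s\}$. The estimator $(S,0)$ has error probability $\delta$.

Fix a prior. We may assume that both signs have positive mass. Let $t_s$ be the prior odds of the sign $-s$ against $s$, and let $\pi_s$ be the conditional law of $z$ given $s$. Put
\[
x_s=\int T_s\,d\pi_s\in\mathcal Z,\qquad\bar k_s=\int k_z\,\pi_s(dz),\qquad V_s=\int\|z-x_{-s}\|^2\,\pi_s(dz).
\]
By Jensen's inequality, $\|x_--x_+\|\le V_-^{1/2}$ and $\|x_+-T(x_-)\|\le\lambda V_+^{1/2}$. Hence
\[
V_++V_-\ge\gamma^2/(1+\lambda^2).
\]
By \eqref{imit}, uniformly in the prior,
\[
H_s:=\int\frac{k_{x_{-s}}h_{x_{-s}}}{\bar k_s}\,d\nu=1+\int\frac{(k_{x_{-s}}-\bar k_s)h_{x_{-s}}}{\bar k_s}\,d\nu=1+\frac\tau4V_s+O(\tau^2).
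\]
We can therefore fix $\tau$ and $c\in(0,1/4]$ such that every prior has $H_\pm\ge3/4$ and $H_+H_-\ge(1+2c)^2$.

Let $R_s$ be the expected posterior mass of the sign $-s$ under the parameter $(s,x_{-s})$. On $\{S=s\}$ and on $\{S=-s\}$ this posterior mass equals, respectively,
\[
\frac{\delta t_sh_{x_{-s}}}{(1-\delta)\bar k_s+\delta t_sh_{x_{-s}}}\qquad\text{and}\qquad\frac{(1-\delta)t_s\bar k_{-s}}{(1-\delta)t_s\bar k_{-s}+\delta h_{x_s}} .
\]
Both expressions are nondecreasing in $t_s$. For $t_s\in[1/2,2]$ they give
\[
R_s=\delta(1+t_sH_s)+O(\delta^2),
\]
uniformly in the prior. Now $t_+t_-=1$. If both odds lie in $[1/2,2]$, then $t_sH_s\ge1+2c$ for some $s$. Otherwise $t_s>2$ for some $s$, and monotonicity gives $R_s\ge\delta(1+2H_s)-O(\delta^2)$, where $2H_s\ge3/2\ge1+2c$. In both cases $\max_sR_s\ge(2+c)\delta$ for $\delta$ small enough. \qed

\end{document}
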